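\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{remark}
\newtheorem*{org}{Organization}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}

\title[Fibration of collapsing manifolds]{Fibration of collapsing manifolds away from essential singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C23, 55R10}
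\keywords{Alexandrov spaces, collapse, fibration theorem, essential singular points, Lipschitz topology}

\begin{document}

\begin{abstract}
Let $M$ be a closed Riemannian manifold collapsing under a lower sectional curvature bound to an Alexandrov space $X$ of dimension $k\neq4$.
Suppose every space of directions of $X$ has radius greater than $\pi/2$.
We prove that $M$ is a locally trivial fiber bundle over $X$, with a uniformly Lipschitz projection close to the Gromov-Hausdorff approximation.
The constant $\pi/2$ is sharp.
The proof rests on a rigidity theorem, valid for all $k$: every rescaled limit of the collapsing manifolds admits a submetry onto a $k$-dimensional Alexandrov space.
For an arbitrary limit of dimension $k\neq 4$, we obtain a fiber bundle away from the points where the radius condition fails.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A sequence of closed $n$-dimensional Riemannian manifolds with sectional curvature $\ge\kappa$ and bounded diameter subconverges to an Alexandrov space $X$.
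If the dimension does not drop, the manifolds are eventually homeomorphic to $X$ by Perelman's stability theorem (\cite{Per:alex}, \cite{K:stab}).
If it drops, they are expected to fiber over $X$, with singular fibers only over the very singular points of $X$.
The basic question is how singular $X$ may be before singular fibers can appear (cf.\ \cite[Problem 1.1]{F:good}).

\begin{prob}\label{prob:main}
Let $X$ be a compact Alexandrov space of dimension $k<n$.
Under which condition on $X$ is every closed $n$-manifold $M$ with sectional curvature $\ge\kappa$, sufficiently close to $X$, a fiber bundle over $X$?
\end{prob}

The known answers are of two kinds.
Those of the first kind produce a fiber bundle when $X$ is nearly smooth.
Yamaguchi \cite{Y:col} did so when $X$ is a Riemannian manifold.
After partial results (\cite{Y:conv}, \cite{RX}, \cite{XY}, \cite{F:fibr}), Jiang-Yao \cite{JY} recently settled the case where every point of $X$ is $(k,\delta)$-strained, even for Alexandrov spaces $M$ without boundary.
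Fujioka \cite{F:iso} allowed finitely many exceptional points, provided they are \textit{weakly $k$-strained}, that is, have $k+1$ pairwise obtuse directions.
In these results distance functions give charts of $X$, and their lifts to $M$ are local fibrations that can be glued by averaging.

The answers of the second kind allow much worse singularities but only give homotopical information.
When $X$ has no proper extremal subsets, Perelman \cite{Per:col} obtained the homotopy exact sequence of a fibration and suggested that $M$ should be a fiber bundle over $X$.
Fujioka \cite{F:good} made this sequence infinitely long and constructed the corresponding spectral sequence.

In this paper we construct a fiber bundle under a condition of the second kind.
The radius of a compact metric space $\Sigma$ is $\rad\Sigma=\min_\xi\max_\eta|\xi\eta|$.
Following Shioya-Yamaguchi \cite{SY}, we call $p\in X$ an \textit{essential singular point} if its space of directions satisfies $\rad\Sigma_p\le\pi/2$.

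\begin{thm}\label{thm:main}
Let $X$ be a compact Alexandrov space of dimension $k<n$, $k\neq4$, without essential singular points.
There is $\Lambda=\Lambda(X,n,\kappa)$ such that for any $\e>0$ the following holds if $\mu>0$ is small enough.
Let $M$ be a closed $n$-dimensional Riemannian manifold with sectional curvature $\ge\kappa$ and let $\theta:M\to X$ be a $\mu$-approximation.
Then there is a locally trivial fibration $f:M\to X$ that is $\Lambda$-Lipschitz, $\Lambda$-co-Lipschitz, and $\e$-close to $\theta$.
Its fiber is a closed topological manifold.
\end{thm}

There is no restriction on the size of the singular set of $X$.
Weakly $k$-strained points are not essential, and a surface has no essential singular points exactly when it has no proper extremal subsets.
Thus, for Riemannian $M$ and $k\neq4$, the theorem contains the two cases proposed as problems in \cite{F:iso}.
It goes well beyond them, especially in high dimensions.

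\begin{ex}\label{ex:main}
\begin{enumerate}
\item Let $X$ be the spherical suspension over the round $(k-1)$-sphere of curvature $r^{-2}$, where $r\le1$ and $k\ge3$.
The poles are weakly $k$-strained only if $r\arccos(-1/k)>\pi/2$, which forces $r\to1$ as $k\to\infty$.
They are not essential for any $r>1/2$.
This is precisely the range in which $X$ has no proper extremal subsets.
\item The constant $\pi/2$ is sharp.
Let $\mathbb Z_2$ rotate both factors of $S^2\times S^1$.
As the circle shrinks, the quotient collapses to $S^2/\mathbb Z_2$, whose poles have $\rad\Sigma_p=\pi/2$.
A generic circle represents twice the generator of the fundamental group of a neighborhood of the circle over a pole.
Hence no fibration is close to the approximation.
Products with tori give examples for all $k\ge2$.
\end{enumerate}
\end{ex}

Under our assumption we have no charts made of distance functions to lift.
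The substitute is the following rigidity theorem, which holds for all $k$.
It says that the collapse has exactly $k$ horizontal dimensions at every point and on every scale.
Its closest precedent is Perelman's splitting theorem \cite{Per:col} for open manifolds of nonnegative curvature whose asymptotic cone has no proper extremal subsets.

\begin{thm}\label{thm:rigid}
Let closed $n$-manifolds $M_i$ with sectional curvature $\ge\kappa$ converge to a compact $k$-dimensional Alexandrov space without essential singular points.
Let $x_i\in M_i$ and $t_i\to0$ be arbitrary.
Then any limit of $(t_i^{-1}M_i,x_i)$ admits a submetry with convex fibers onto a $k$-dimensional Alexandrov space of nonnegative curvature without essential singular points.
\end{thm}

The bases of these submetries, which we call models, change with the scale and may also change along a fiber.
We therefore assemble the fibration from local pieces living on unboundedly many scales.
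The pieces are glued with Sullivan's Lipschitz topology \cite{Su}, and a monotonicity property of the models keeps the errors from accumulating.

The argument is local on $X$, so it also applies to arbitrary limit spaces.

\begin{thm}\label{thm:loc}
Let $X$ be any compact Alexandrov space of dimension $k<n$, $k\neq4$.
Let $U\subset X$ be an open set whose closure has a neighborhood without essential singular points, and let $\e>0$.
If $\mu$ is small enough, then for $M$ and $\theta$ as in Theorem \ref{thm:main} there are an open set $\hat U\subset M$ and a locally trivial fibration $f:\hat U\to U$ with compact fibers that is $\e$-close to $\theta$.
The set $\hat U$ contains every $x$ with $B(\theta(x),\e)\subset U$.
\end{thm}

\begin{rem}\label{rem:short}
Theorem \ref{thm:main} does not prove all that Perelman suggested.
The absence of essential singular points implies the absence of proper extremal subsets (see \cite{Pet:semi}), but for $k\ge3$ the converse fails.
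We also use the smoothness of $M$.
Finally, the assumption $k\neq4$ enters through Sullivan's approximation theorem, which is false in dimension four \cite{DS}.
We do not know whether any of these three restrictions is necessary.
\end{rem}

\begin{org}
Sections \ref{sec:note} and \ref{sec:pre} fix the notation and state the results we quote.
In Section \ref{sec:hor}, we prove Theorem \ref{thm:rigid} and define a partial order on models.
In Section \ref{sec:glue}, we introduce the local pieces of the fibration and show how to glue them.
Theorem \ref{thm:main} is proved in Section \ref{sec:prf}, and Theorem \ref{thm:loc} in Section \ref{sec:gen}.
\end{org}

\section{Notation and conventions}\label{sec:note}

We may assume $\kappa=-1$ and $k\ge1$.
We fix a compact $k$-dimensional Alexandrov space $X$ and a sequence $M_i$ of closed $n$-manifolds with sectional curvature $\ge-1$ converging to $X$, with approximations $\theta_i:M_i\to X$.
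For $a\in X$, we denote by $\hat a\in M_i$ a lift of $a$.
We often omit the index $i$ and pass to subsequences without changing the notation.
The letters $c$ and $C$ denote positive constants that may depend on the sequence, but not on $i$ or on the points and scales under consideration.

The distance is denoted by $|xy|$ and the open ball by $B(x,r)$.
A map $f$ is \textit{$\Lambda$-co-Lipschitz} if $f(B(x,r))\supset B(f(x),r/\Lambda)$ for all $x$ and $r$.
A \textit{submetry} is a $1$-Lipschitz and $1$-co-Lipschitz map.
A function is \textit{$\lambda$-concave} if its second derivative along unit speed geodesics is at most $\lambda$ in the barrier sense.
By the Bishop-Gromov inequality, the $M_i$ are doubling metric spaces with a common constant.

The spaces $\R^k$ and $\R^A$, where $A$ is a finite set, carry the maximum norm when they are targets of maps, so their balls are cubes.
Inequalities between elements of $\R^A$ are understood coordinatewise.

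\section{Preliminaries}\label{sec:pre}

\subsection{Alexandrov spaces}\label{sec:alex}

We refer to \cite{BGP} and \cite{Pet:semi} for the basic theory.
The tangent cone at $p$ is denoted by $T_p$.
A Lipschitz semiconcave function $f$ has a differential $d_pf:T_p\to\R$, which is concave and positively homogeneous.
At almost every point, $T_p$ is Euclidean and $d_pf$ is linear (\cite{OS}).
The base of a submetry from an Alexandrov space is an Alexandrov space with the same lower curvature bound (\cite[4.6]{BGP}).

\begin{thm}[\cite{GP}]\label{thm:gp}
An Alexandrov space with curvature $\ge1$ and radius $>\pi/2$ is homeomorphic to a sphere.
\end{thm}

\begin{thm}[\cite{Per:alex}, \cite{K:stab}]\label{thm:stab}
Every point of an Alexandrov space has a neighborhood homeomorphic to its tangent cone.
If pointed $k$-dimensional Alexandrov spaces $(N_j,o_j)$ with curvature $\ge-1$ converge to a $k$-dimensional space $(N,o)$, then for any $R>0$ the approximations $B(o_j,R)\to N$ are $o(1)$-close to open embeddings.
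\end{thm}

In particular, an Alexandrov space without essential singular points is a topological manifold without boundary.

\subsection{Lipschitz topology}\label{sec:lip}

A \textit{Lipschitz $k$-manifold} is a separable metric space that is locally bi-Lipschitz homeomorphic to open subsets of $\R^k$.
We need two theorems of Sullivan \cite{Su}.
Detailed proofs were given by Tukia-Vais\"al\"a \cite[\S\S3--4]{TV}; for the first, see also \cite[Proposition 6.1]{Al}.

\begin{thm}\label{thm:ext}
Let $V\subset\R^k$ be open and $K\subset V$ compact.
For any $\eta>0$ there is $\delta>0$ such that for any $L$ there is $L'$ with the following property.
Every $L$-bi-Lipschitz map $g:V\to\R^k$ with $|g-\id|\le\delta$ coincides on $K$ with an $L'$-bi-Lipschitz homeomorphism $g'$ of $\R^k$ with $|g'-\id|\le\eta$.
\end{thm}

It is important for us that $\delta$ does not depend on $L$.

\begin{thm}\label{thm:app}
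If $k\neq4$, every open embedding between Lipschitz $k$-manifolds can be uniformly approximated by locally bi-Lipschitz open embeddings.
\end{thm}

A \textit{topological submersion} between manifolds is a map that is a coordinate projection in suitable topological charts around each point.

\begin{thm}[{\cite[6.14]{Si}}]\label{thm:si}
A proper topological submersion is a locally trivial fibration.
\end{thm}

\section{Horizontal structure of rescaled limits}\label{sec:hor}

In Sections \ref{sec:hor}--\ref{sec:prf} we assume that $X$ has no essential singular points.
The dimension $k$ is arbitrary until Section \ref{sec:prf}.

\subsection{Horizontal planes}\label{sec:plane}

We first show that at every point of $M_i$, the directions to distant points almost lie in a $k$-plane.
Angle comparison only bounds the angles between these directions from below.
The upper bound on the dimension comes from a fixed point argument.

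\begin{lem}\label{lem:link}
For any $p\in X$ there is a finite set $A_p\subset X\setminus\{p\}$ with the following property.
Let $a_1,\dots,a_m$ be points of $X\setminus\{p\}$, not necessarily distinct, that include all points of $A_p$.
Let $x_i\in M_i$ converge to $p$ and identify $T_{x_i}M_i$ isometrically with $\R^n$.
Suppose that for each $j$ the directions of some shortest paths from $x_i$ to $\hat a_j$ converge to $v_j\in\R^n$.
Then the convex cone generated by $v_1,\dots,v_m$ is a $k$-dimensional linear subspace.
\end{lem}

\begin{proof}
If $a$ is an interior point of a shortest path leaving $p$ in the direction $\zeta$, then $d_p|a\cdot|=-\cos|\zeta\cdot|$ on $\Sigma_p$.
Such directions are dense and $\rad\Sigma_p>\pi/2$.
Hence we can choose $A_p$ so that $\max_{a\in A_p}d_p|a\cdot|>0$ on $\Sigma_p$.

Put $b_j:=d_p|a_j\cdot|$.
Magnify $M_i$ by factors tending to infinity so slowly that $(M_i,x_i)$ converges to $T_p$ and $|\hat a_j\cdot|-|\hat a_jx_i|$ converges to $b_j$.
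For a unit vector $\xi$, let $E_i(\xi)\in T_p$ be the image of $\exp_{x_i}\xi$ under the approximation.
Since $T_p$ is homeomorphic to $\R^k$ by Theorem \ref{thm:gp}, a perturbation of size $o(1)$ makes $E_i:S^{n-1}\to T_p$ continuous.
The functions $|\hat a_j\cdot|$ are $o(1)$-concave on bounded sets, so
\begin{equation}\label{eq:exit}
b_j(E_i(\xi))\le-\langle v_j,\xi\rangle+o(1)
\end{equation}
uniformly in $\xi$.

Let $S$ be the set of unit vectors in the cone generated by the $v_j$.
For $\eta\in\Sigma_p$ put
\[\varphi_j(\eta):=\max\{b_j(\eta),0\},\qquad u(\eta):=\sum_j\varphi_j(\eta)v_j.\]
Choose $\xi_i$ with $E_i(\xi_i)\to\eta$.
Then \eqref{eq:exit} gives $\langle u(\eta),\xi_i\rangle\le-\sum_j\varphi_j(\eta)^2+o(1)$.
Thus $|u|$ is bounded away from zero, and $\bar u:=u/|u|$ is a continuous map $\Sigma_p\to S$.
On $S$, the function $\max_j\langle v_j,\cdot\rangle$ has a positive lower bound.
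By \eqref{eq:exit}, $E_i(S)$ misses the vertex of $T_p$ for large $i$.
Composing $E_i\circ\bar u$ with the radial projection, we obtain a map $F_i:\Sigma_p\to\Sigma_p$ that factors through $S$.

Suppose $F_i(\eta)=\eta$.
If $\varphi_j(\eta)>0$, then $b_j(E_i(\bar u(\eta)))>0$, so $\langle v_j,\bar u(\eta)\rangle\le o(1)$.
It follows that $|u(\eta)|=\sum_j\varphi_j(\eta)\langle v_j,\bar u(\eta)\rangle\le o(1)$, which is impossible for large $i$.
Hence $F_i$ has no fixed points.
Since $\Sigma_p$ is a sphere, $F_i$ is homotopic to the antipodal map, and therefore $\tilde H_{k-1}(S)\neq0$.
But $S$ is contractible unless the cone is a linear subspace, in which case $S$ is its unit sphere.
\end{proof}

For a finite set $A\subset X$, define
\[\beta=(\beta_a)_{a\in A}:M_i\to\R^A,\qquad\beta_a:=\frac12|\hat a\cdot|^2.\]
The corresponding map on $X$ is also denoted by $\beta$.
Each $\beta_a$ is $C$-Lipschitz and $C$-concave.
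Let $G_a(x)\subset T_xM_i$ be the set of vectors $-|x\hat a|v$, where $v$ is the direction of a shortest path from $x$ to $\hat a$, and put $G_a(\hat a):=\{0\}$.
Then $d_x\beta_a=\min_{g\in G_a(x)}\langle g,\cdot\rangle$, and
\begin{equation}\label{eq:conc}
\beta_a(\exp_x\ell\xi)\le\beta_a(x)+\ell\langle g,\xi\rangle+C\ell^2
\end{equation}
for all $g\in G_a(x)$, unit vectors $\xi$, and $\ell\ge0$.

\begin{prop}\label{prop:plane}
There is a finite set $A_0\subset X$ such that for any finite $A\supset A_0$ there are $c>0$ and positive numbers $\nu_i\to0$ with the following property.
For large $i$, every $x\in M_i$ has a $k$-plane $H_x\subset T_xM_i$ such that
\begin{enumerate}
\item every vector of $\bigcup_aG_a(x)$ is $\nu_i$-close to $H_x$;
\item for any choice of $g_a\in G_a(x)$, the convex hull of the projections of the $g_a$ to $H_x$ contains the $c$-ball of $H_x$ around the origin.
\end{enumerate}
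\end{prop}

\begin{proof}
Call a collection of vectors \textit{$c$-wide} if the conclusion of (2) holds for some $k$-plane.
By Lemma \ref{lem:link} and an argument by contradiction, each $p\in X$ has a neighborhood $U_p$ and a constant $c_p>0$ such that, for large $i$ and $\theta_i(x)\in U_p$, every choice $(g_a)_{a\in A_p}$ is $c_p$-wide.
Cover $X$ by finitely many $U_p$.
Let $A_0$ be the union of the corresponding $A_p$ and let $2c$ be the least of the $c_p$.

Let $H_x$ be a $k$-plane minimizing the largest distance to a vector of $\bigcup_aG_a(x)$.
Suppose $x_i\to q$ and the sets $\bigcup_aG_a(x_i)$ converge to $G\subset\R^n$.
Lemma \ref{lem:link} at $q$ shows that any $k+1$ vectors of $G$ are linearly dependent (add $A_q$ to the list, and note that $a=q$ only contributes the zero vector).
Thus $G$ lies in a $k$-plane, which proves (1).
A limit of choices $(g_a)$ at $x_i$ is $2c$-wide and lies in $H=\lim H_{x_i}$.
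The projection from $H$ to the plane witnessing the wideness is an isomorphism that does not increase norms.
Hence the convex hull of the limit vectors contains the $2c$-ball of $H$, which proves (2).
\end{proof}

Fix $A\supset A_0$ and write $\xi^H$ for the projection of $\xi\in T_xM_i$ to $H_x$.
In the next lemma the geodesic need not be minimizing.

\begin{lem}\label{lem:geod}
If $\xi\in T_xM_i$ is a unit vector and $y=\exp_x\ell\xi$, then
\begin{align}
\max_a(\beta_a(x)-\beta_a(y))&\ge c\ell|\xi^H|-C\ell(\nu_i+\ell),\label{eq:low}\\
|\beta(x)-\beta(y)|&\le C\ell(|\xi^H|+\nu_i+\ell).\label{eq:up}
\end{align}
\end{lem}

\begin{proof}
Proposition \ref{prop:plane} and \eqref{eq:conc} give \eqref{eq:low}, as well as
\[\max_a(\beta_a(y)-\beta_a(x))\le C\ell(|\xi^H|+\nu_i+\ell).\]
Let $\zeta$ be the direction of the reversed geodesic at $y$.
Comparing the last inequality with \eqref{eq:low} for $\zeta$, we get $|\zeta^H|\le C(|\xi^H|+\nu_i+\ell)$.
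The displayed inequality for $\zeta$ now gives \eqref{eq:up}.
\end{proof}

\subsection{Submetries}\label{sec:subm}

A \textit{blow-up} is a limit $(Y,o,\beta)$ of pointed spaces $(t_j^{-1}M_{i_j},x_j)$ together with the maps $t_j^{-1}(\beta-\beta(x_j))$, where $i_j\to\infty$ and $t_j\to0$.
The space $Y$ has nonnegative curvature and the $\beta_a$ are concave on it.
By diagonal arguments, the class of blow-ups is closed under rescaling, change of base point, and limits.
It also contains the limits of unbounded magnifications of $X$.
Theorem \ref{thm:rigid} follows from the next statement.

\begin{thm}\label{thm:subm}
Let $(Y,o,\beta)$ be a blow-up.
The set $N:=\beta(Y)\subset\R^A$ is closed and carries a metric, $C$-bi-Lipschitz equivalent to that of $\R^A$, for which $\beta:Y\to N$ is a submetry with convex fibers.
With this metric, $N$ is a $k$-dimensional Alexandrov space of nonnegative curvature without essential singular points.
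\end{thm}

\begin{proof}
We write $M_j$ for the rescaled manifolds and $y_j\in M_j$ for points converging to $y\in Y$.
On bounded subsets of $M_j$, the error terms in Lemma \ref{lem:geod} tend to zero.
Hence
\begin{equation}\label{eq:bal}
\max_a(w_a-w'_a)\ge c|w-w'|\qquad\text{for all }w,w'\in N.
\end{equation}
In particular, the fiber over $w\in N$ equals $\{\beta\ge w\}$, which is convex.

\textit{Step 1.
For $y\in Y$ and $w\in N$, we have $\dist(y,\beta^{-1}(w))\le C|\beta(y)-w|$.}

Let $w=\beta(z)$ and put $h:=\min_a(\beta_a-\beta_a(z_j))$ on $M_j$.
Fix $\gamma>0$.
Consider a point $x$ at bounded distance from $y_j$ with $h(x)\le-\gamma$.
Let $\xi$ be the direction of a shortest path from $x$ to $z_j$, of length $\ell$.
Lemma \ref{lem:geod}, applied at both ends of this path, gives $\ell|\xi^H|\le C|h(x)|+o(1)$.
For each $a$ realizing the minimum at $x$, almost concavity gives $d_x\beta_a(\xi)\ge|h(x)|/\ell-o(1)$.
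By Proposition \ref{prop:plane}(1), the same holds for $d_x\beta_a(\xi^H)$.
Thus, for large $j$, $h$ increases at a rate at least $c$ in the direction of $\xi^H$.
Consequently, a minimum point of
\[\max\{-h-\gamma,0\}+\frac c2|y_j\cdot|\]
satisfies $h\ge-\gamma$ and lies within $2|h(y_j)|/c$ of $y_j$.
Letting $j\to\infty$ and $\gamma\to0$ proves the claim.
Since $Y$ is proper, it follows that $N$ is closed.

Call a function on $Y$ \textit{liftable} if it is a limit of uniformly Lipschitz functions on $M_j$ that are $o(1)$-concave on bounded sets.

\textit{Step 2.
A liftable function that is bounded below on a fiber is constant on it.}

Let $y\neq y'$ lie in this fiber and let $\xi_j$ be the direction of a shortest path from $y_j$ to $y'_j$.
By \eqref{eq:low}, $\xi_j^H\to0$.
By \eqref{eq:up}, the complete geodesics tangent to $\xi_j$ converge to a curve $\R\to Y$ that stays in the fiber.
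It passes through $y$ and $y'$.
Along it the function is concave and bounded below, hence constant.

\textit{Step 3.
The fibers are equidistant.}

Let $\lambda\in\R^A$, $\lambda\ge0$, and $f:=\sum_a\lambda_a\beta_a$.
For $s>0$ put
\[f_s(z):=\min_{z'}\left(f(z')+\frac{|zz'|^2}{2s}\right).\]
This function is liftable.
Indeed, define it on $M_j$ by the same formula.
A minimizer $z'$ satisfies $|zz'|\le C|\lambda|s$.
Move $z$ and $z'$ along unit speed geodesics whose directions are parallel along a shortest path $zz'$.
By the second variation formula, the second derivative of $|zz'|^2/2$ is at most $t_j^2|zz'|^2$ in the barrier sense.
As $f$ is $o(1)$-concave, so is $f_s$.
Since $f-f_s$ is bounded, Step 2 shows that $f_s$ is constant on each fiber.

Let $K_z\subset\R^A$ be the image of the closed unit ball of $T_z$ under $d_z\beta$.
Then
\[\lim_{s\to0}\frac{f(z)-f_s(z)}s=\frac12\Bigl(\min_{v\in K_z}\sum_a\lambda_av_a\Bigr)^2.\]
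Hence, for each $\lambda\ge0$, the minimum of $\sum_a\lambda_av_a$ on $K_z$ depends only on $\beta(z)$.

Call $y\in Y$ \textit{generic} if $T_y$ is Euclidean and $d_y\beta$ is linear.
For such $y$, let $V:=d_y\beta(T_y)$.
By Step 1, the magnifications of $N$ at $\beta(y)$ converge to $V$.
Therefore $d_z\beta(T_z)\subset V$ for every $z$ in the fiber of $y$.
By \eqref{eq:bal}, $V$ contains no nonzero vector $v\ge0$.
This has two consequences.
First, the coordinatewise concave map $d_z\beta$ is affine along geodesics, so $K_z$ is convex.
Second, by separation, $V$ is annihilated by a vector with positive coordinates, so every linear form on $V$ is given by some $\lambda\ge0$.
Thus $K_z$ and $K_y$ have the same support function, and $K_z=K_y$.

For any $y_0$ and almost every $y_1$, almost all points of a shortest path $\sigma:[0,\ell]\to Y$ from $y_0$ to $y_1$ are generic.
This follows from Fubini's theorem, since contracting shortest paths toward $y_0$ by a factor $s$ multiplies distances by at least $s$.
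Let $\beta(y_0')=\beta(y_0)$ and let $m(s)$ be the distance from $y_0'$ to the fiber of $\sigma(s)$.
By Step 1, $m$ is Lipschitz.
Suppose $\sigma(s)$ is generic and let $z$ be a point of its fiber closest to $y_0'$.
Since $(\beta\circ\sigma)'(s)\in K_{\sigma(s)}=K_z$, there are points within $u+o(u)$ of $z$ at which $\beta$ equals $\beta(\sigma(s+u))+o(u)$.
Step 1 now gives $m(s+u)\le m(s)+u+o(u)$.
Hence $m(\ell)\le\ell=|y_0y_1|$.
By continuity this holds for all $y_1$, which proves the claim.

We give $N$ the distance between fibers.
Then $\beta$ is a submetry, $N$ has nonnegative curvature, and the coordinate functions are concave on $N$.
The equivalence of the two metrics follows from Step 1.

\textit{Step 4.
The space $N$ has dimension $k$ and no essential singular points.}

At a generic point we have $\dim N=\dim V$.
Passing to the tangent cone, we may assume that $Y$ is Euclidean and $\beta$ is linear, and we must show that its rank is $k$.
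Let $g_a\in\R^n$ be limits of vectors of $G_a(x_j)$.
For a unit vector $e\in Y$, let $\xi(e)\in\R^n$ be a limit of directions from $x_j$ to $e_j$, taken along a fixed ultrafilter.
The map $\xi$ does not decrease angles.
Hence $\xi(-e)=-\xi(e)$, so $\xi$ preserves angles and extends to a linear isometry $Y\to\R^n$.
Applying \eqref{eq:conc} to $\pm e$ gives $\beta_a(e)=\langle g_a,\xi(e)\rangle$.
If $g_a\neq0$, then $\beta_a$ decreases at the rate $|g_a|$ along the limit of shortest paths to $\hat a$.
It follows that $g_a\in\xi(Y)$.
So the rank of $\beta$ is the dimension of the span of the $g_a$, which is $k$ by Proposition \ref{prop:plane}.

Return to a general $Y$, and let $w\in N$ and $\eta\in\Sigma_w$.
By \eqref{eq:bal}, the differential $l$ of some coordinate function $w_a$ satisfies $l(\eta)>0$.
Put $L:=\lim|x_j\hat a|$, measured before rescaling.
Then $l$ is $L$-Lipschitz, and shortest paths to $\hat a$ yield $\zeta\in\Sigma_w$ with $l(\zeta)=-L$.
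Letting $R\to\infty$ in $l(\eta)\le l(R\zeta)+L|\eta,R\zeta|$, we get $l(\eta)\le-L\cos\angle(\eta,\zeta)$.
Hence $\angle(\eta,\zeta)>\pi/2$.
\end{proof}

\begin{cor}\label{cor:emb}
After enlarging $A$, the map $\beta:X\to\R^A$ is a bi-Lipschitz embedding.
\end{cor}

\begin{proof}
A limit $Y$ of unbounded magnifications of $X$ is a $k$-dimensional blow-up.
At its generic points $d\beta$ is injective, so the convex fibers through them are points.
By equidistance, all fibers are points.
An argument by contradiction now gives $r>0$ such that $|\beta(p)-\beta(q)|\ge c|pq|$ whenever $|pq|\le r$.
Adding an $r/4$-net to $A$ takes care of the other pairs.
\end{proof}

From now on $A$ is fixed as in this corollary.

\subsection{Models}\label{sec:model}

A \textit{configuration} is a pair $(x,t)$ with $x\in M_i$ and $0<t\le1$.
It determines the pointed space $(t^{-1}M_i,x)$ and the map
\[b=b_{x,t}:=t^{-1}(\beta-\beta(x)).\]
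A limit of configurations with $i\to\infty$ is either a blow-up or a rescaled copy of $X$.
In both cases the limit map is a submetry onto a closed set $N\subset\R^A$, equipped with a metric $C$-equivalent to that of $\R^A$.
We call $N$, together with this metric and the limit $t(N)\in[0,1]$ of the scales, a \textit{model}.
Every model is a topological $k$-manifold containing $0$.
Unless we speak of its Alexandrov geometry, balls and distances in a model refer to the norm of $\R^A$.

Models converge if the sets, the metrics, and the scales converge, uniformly on bounded sets.
A model depends continuously on the limit of configurations it comes from, so the space $\mathcal N$ of models is compact and metrizable.
Put $\mathcal N_0:=\{N\mid t(N)=0\}$.
If $N$ is a model, $w\in N$, and $0<\sigma\le1$, then $\sigma^{-1}(N-w)$ is a model, with the obvious metric and the scale $\sigma t(N)$.
For $N\in\mathcal N_0$ any $\sigma>0$ is allowed.

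By precompactness, the configurations in $M_i$ approach the compact set of limits uniformly as $i\to\infty$.
For each configuration choose a nearest limit, and denote its model by $N(x,t)$.
Passing to convergent subsequences, we obtain the following fact.

\begin{lem}\label{lem:move}
Suppose $i_j\to\infty$ and $N(x_j,t_j)\to N$.
If $|x_jx'_j|/t_j$ is bounded, $b_{x_j,t_j}(x'_j)\to w$, and $\sigma_j$ tends to an allowed value $\sigma$, then $w\in N$ and $N(x'_j,\sigma_jt_j)\to\sigma^{-1}(N-w)$.
Every $w\in N$ arises from such points with $|x_jx'_j|\le(C|w|+o(1))t_j$.
\end{lem}

Let $d_N$ denote the Alexandrov metric of $N$.
For $N,N'\in\mathcal N_0$, write $N\preceq N'$ if there is a map $\iota:N\to N'$ such that for all $w,w'\in N$,
\[d_{N'}(\iota w,\iota w')\ge d_N(w,w'),\qquad d_{N'}(0,\iota w)=d_N(0,w),\qquad\iota w\ge w.\]

\begin{lem}\label{lem:order}
\begin{enumerate}
\item The relation $\preceq$ is a closed partial order on $\mathcal N_0$.
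In particular, every nonempty closed subset of $\mathcal N_0$ has a maximal element.
\item If $i_j\to\infty$, $s_j\le t_j\to0$, $N(x_j,t_j)\to N$, and $N(x_j,s_j)\to N'$, then $N\preceq N'$.
In particular, $N\preceq\sigma^{-1}N$ for $0<\sigma\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1)
Closedness follows by taking ultralimits of the maps $\iota$.
Suppose $\iota:N\to N'$ and $\iota':N'\to N$ are as in the definition.
A noncontracting self-map of a compact metric space is a surjective isometry, so $\iota'\iota$ is an isometry of each closed $d_N$-ball around $0$.
It preserves the volume and does not decrease any coordinate, hence it is the identity.
Thus $\iota=\id$ and $N=N'$.
Maximal elements exist by compactness and Zorn's lemma.

(2)
If $s_j/t_j\to\sigma>0$, then $N'=\sigma^{-1}N$, and we obtain $\iota$ by contracting shortest paths toward $0$ by the factor $\sigma$.
Suppose $s_j/t_j\to0$ and let $Y$ and $Y'$ be the blow-ups at the scales $t_j$ and $s_j$.
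We take limits along an ultrafilter.
For $w\in N\setminus\{0\}$, let $y\in Y$ be a point over $w$ closest to $o$.
Shortest paths from $x_j$ to $y_j$ converge to a ray $\gamma_w$ in $Y'$.
The functions $(|y_j\cdot|-|y_jx_j|)/s_j$ converge to a $1$-Lipschitz liftable function $u_w$ on $Y'$, and $u_w(\gamma_w(r))=-r$.

We claim that $u_w(z)\ge0$ for every $z\in Y'$ with $\beta(z)=0$.
The directions $\xi_j$ from $x_j$ to $z_j$ satisfy $\xi_j^H\to0$ by \eqref{eq:low}.
For fixed small $\sigma>0$, the points $\exp_{x_j}\sigma t_j\xi_j$ converge into the fiber of $o$ in $Y$ by \eqref{eq:up}.
Their distance from $y_j$ is therefore at least $|y_jx_j|-o(t_j)$.
Along these geodesics $|y_j\cdot|$ is $C/(t_j|oy|)$-concave.
Comparing difference quotients gives $u_w(z)\ge-C\sigma|oz|/|oy|$, and the claim follows as $\sigma\to0$.

Hence $u_w$ is bounded below on every fiber.
By Step 2 above, it descends to a $1$-Lipschitz function on $N'$.
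In particular $\beta\circ\gamma_w$ is a ray.
Let $\alpha$ be the comparison angle between $w$ and $w'$ at $0$ in $N$.
The monotonicity of comparison angles in $M_{i_j}$ gives $u_w(\gamma_{w'}(r))\ge-r\cos\alpha$, so
\[d_{N'}(\beta\gamma_w(R),\beta\gamma_{w'}(r))\ge R-r\cos\alpha.\]
Let $R\to\infty$ and use the monotonicity in $N'$.
All comparison angles between the two rays are then at least $\alpha$.
Thus $\iota w:=\beta(\gamma_w(d_N(0,w)))$ is noncontracting.
Finally, $\iota w\ge w$ by the almost concavity of $\beta$ along the paths $x_jy_j$.
\end{proof}

\section{Gluing of coordinates}\label{sec:glue}

\subsection{Families of bi-Lipschitz maps}\label{sec:fam}

We need to glue bi-Lipschitz maps of $\R^k$ with Lipschitz dependence on a parameter.
We derive this from Theorem \ref{thm:ext}.
The gluing over colored cubes follows Tukia-V\"ais\"al\"a \cite{TV:ext}.
The parameter is handled by changing only a sparse set of cubes at a time, as in Thurston's fragmentation \cite{Th}.

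\begin{lem}\label{lem:fam}
Let $P$ be a metric space with doubling constant $D$, and give $P\times\R^k$ the maximum metric.
There is $c_1\in(0,1/10)$ such that for any $\eta>0$ there is $\delta>0$ such that for any $L$ there is $L'$ with the following property.

Let $E\subset P\times\R^k$ and let $t:E\to(0,\infty)$ be $1$-Lipschitz.
For each $z=(p,y)\in E$, let $h_z:B(y,t(z))\to\R^k$ be $L$-bi-Lipschitz.
Suppose that whenever $z'\in E$ and $|zz'|\le t(z)/10$, the map $h_z^{-1}\circ h_{z'}$ is defined on $B(y,t(z)/2)$ and is $\delta t(z)$-close to the identity.
Then there is a map $\Psi:\bigcup_{z\in E}B(z,c_1t(z))\to\R^k$ such that on each $B(z,c_1t(z))$,
\begin{enumerate}
\item $\Psi$ is $L'$-Lipschitz and each $\Psi(p',\cdot)$ is $L'$-bi-Lipschitz;
\item each $h_z^{-1}\circ\Psi(p',\cdot)$ is defined and is $\eta t(z)$-close to the identity.
\end{enumerate}
The constants depend on $P$ only through $D$.
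\end{lem}

\begin{proof}
We use a large integer $Q$, a number $\sigma\ll1/Q$, and $c_1\ll\sigma Q^{-k}$.
They depend only on $k$ and $D$, and $Q$ is specified in Step 4.

\textit{Step 1.
Tiles.}
For each $r\in2^{\mathbb Z}$, fix a maximal $r$-separated set $P_r\subset P$.
A \textit{tile} is a triple $\alpha=(r,v,q)$ with $v\in P_r$ and $q\in r\mathbb Z^k$ such that some $z\in E$ satisfies
\[|z,(v,q)|\le t(z)/100,\qquad\sigma t(z)\le r<2\sigma t(z).\]
Fix such a $z$ and put $h_\alpha:=h_z$.
We call $r$ the size and $(v,q)$ the center of $\alpha$.
For any $z\in E$, the tiles centered in $B(z,t(z)/50)$ have sizes between $\sigma t(z)/2$ and $4\sigma t(z)$.
Two tiles are \textit{adjacent} if the distance between their centers is at most ten times the larger size.
Adjacent tiles have comparable sizes, and the closeness assumption applies to their maps.
By the doubling property, the tiles can be colored by $1,\dots,m$, where $m=m(k,D)$, so that adjacent tiles have different colors.
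We also fix a linear order on the set of tiles.

\textit{Step 2.
Gluing without parameters.}
Let $J$ be a set of tiles all of which satisfy $|pv|\le3r$ for a common $p\in P$.
Put $C_\alpha^l:=B(q,(2-l/2m)r)$ for $0\le l\le2m$.
Members of $J$ whose cubes meet are adjacent.
By induction on $\nu$, we define a map $F$ on the union of the $C_\alpha^{2\nu}$ over the $\alpha\in J$ of color at most $\nu$.
On $C_\alpha^{2\nu}$ it has the form $h_\alpha\circ g_\alpha$, where $g_\alpha$ is an $L_\nu$-bi-Lipschitz homeomorphism of $\R^k$ that is $\eta_\nu r$-close to the identity.
For the first color take $g_\alpha=\id$.

Let $\alpha\in J$ have color $\nu+1$.
Let $V^l$ be the intersection of $C_\alpha^l$ with the union of the $C_{\alpha'}^l$ over the $\alpha'\in J$ of smaller color.
On $V^{2\nu+1}$ the map $h_\alpha^{-1}\circ F$ is defined and is $C(\eta_\nu+\delta/\sigma)r$-close to the identity.
It is also bi-Lipschitz.
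Indeed, two points at distance less than $r/100m$ lie in a common $C_{\alpha'}^{2\nu}$, and for the other pairs the closeness to the identity suffices.
Apply Theorem \ref{thm:ext} to $V^{2\nu+1}$ and the closure of $V^{2\nu+2}$, and let $g_\alpha$ be the resulting homeomorphism.
We choose it once and for all as a function of $\alpha$, these two sets, and the map.
Up to similarity, only finitely many pairs of sets occur.
Hence, given $\eta_m$, we can choose $\eta_{m-1},\dots,\eta_1,\delta$ in this order, independently of $L$.

Denote the final map by $F_J$.
Let $z=(p,y)\in E$ and suppose $J$ contains all tiles centered in $B(z,t(z)/100)$ with $|pv|\le r$.
Then $F_J$ is defined on $B(y,t(z)/200)$.
There $h_z^{-1}\circ F_J$ is bi-Lipschitz and $C\eta_m\sigma t(z)$-close to the identity, by the argument just used.
The map $g_\alpha$ depends only on the members of $J$ joined to $\alpha$ by chains of at most $m$ adjacent tiles.
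So the construction is \textit{local}: the value of $F_J$ at $y'\in B(y,t(z)/200)$ depends only on the members with $|q-y'|<R\sigma t(z)$, where $R=R(k,D)$.

\textit{Step 3.
Interpolation.}
Let $g$ be a bi-Lipschitz homeomorphism of $\R^k$ supported in a cube $\Delta$, and let $q\in\Delta$.
The Alexander isotopy
\[A_s^q(g)(y):=q+s\bigl(g(q+(y-q)/s)-q\bigr),\qquad A_0^q(g):=\id,\]
is supported in $\Delta$ for $0\le s\le1$.
It increases neither the bi-Lipschitz constant nor the displacement of $g$.
In the uniform norm it is $1$-Lipschitz in $g$, and it is $(\operatorname{Lip}g+2)\diam\Delta$-Lipschitz in $s$.

Let $S$ be a finite set of tiles whose points $q$ lie in $\Delta$.
Let $g_e$, $e\in\{0,1\}^S$, be bi-Lipschitz homeomorphisms supported in $\Delta$.
We extend this family to $s\in[0,1]^S$ by recursion.
If $\alpha=(r,v,q)$ is the last element of $S$ and $s=(s',s_\alpha)$, put
\[g_s:=g_{(s',0)}\circ A_{s_\alpha}^q\bigl(g_{(s',0)}^{-1}\circ g_{(s',1)}\bigr).\]
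The following properties are immediate by induction on $\#S$.
\begin{itemize}
\item[(i)] The displacement of $g_s$ is at most $3^{\#S}$ times the largest displacement of the $g_e$.
Its bi-Lipschitz constant, and its Lipschitz constant in $s$ divided by $\diam\Delta$, are bounded in terms of $\#S$ and the constants of the $g_e$.
\item[(ii)] The construction commutes with restriction to faces of $[0,1]^S$ and with composition on the left by a fixed homeomorphism supported in $\Delta$.
\item[(iii)] Suppose $S$ is divided among disjoint cubes and $g_e$ is a product of maps supported in these cubes, each depending only on the coordinates of $e$ belonging to its cube.
Then $g_s$ is the product of the corresponding interpolations.
\end{itemize}

\textit{Step 4.
Definition of $\Psi$.}
Choose $Q^k$ disjoint, evenly spaced closed intervals in $(1,2)$, indexed by $(\mathbb Z/Q)^k$.
The \textit{weight} of $\alpha=(r,v,q)$ is the function $s_\alpha(p'):=\chi(|p'v|/r)$ on $P$.
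Here $\chi$ is affine on the interval indexed by $q/r$, equals $1$ to its left, and equals $0$ to its right.

Let $z=(p,y)\in E$ and $B:=B(p,c_1t(z))$.
A tile whose weight is not identically zero on $B$ and whose cube meets $B(y,t(z)/200)$ has size between $\sigma t(z)/2$ and $4\sigma t(z)$, and it satisfies $|pv|\le3r$.
There are at most $m'=m'(k,D)$ such pairs $(r,v)$.
Put $R':=100m'R$ and take $Q>10R'$.
Let $S$ be the set of tiles with $|q-y|\le R'\sigma t(z)$ whose weight on $B$ is neither identically $0$ nor identically $1$.
Since $c_1$ is small, for each $(r,v)$ only one class of $q/r$ modulo $Q$ can occur in $S$.
Hence $\#S\le m'$.

For $e\in\{0,1\}^S$, let $J(e)$ consist of the tiles of weight identically $1$ on $B$ and the $\alpha\in S$ with $e_\alpha=1$.
By Step 2, we have $F_{J(e)}=F_{J(0)}\circ g_e$ on $B(y,t(z)/200)$, with homeomorphisms $g_e$ supported in $B(y,2R'\sigma t(z))$.
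On $B(z,c_1t(z))$ define
\[\Psi(p',y'):=F_{J(0)}\bigl(g_{s(p')}(y')\bigr),\qquad s(p'):=(s_\alpha(p'))_{\alpha\in S}.\]
The weights in $S$ are $C/t(z)$-Lipschitz.
So (1) and (2) follow from (i) if $\eta_m$ is small enough.

It remains to see that two points $z,\tilde z\in E$ give the same value at a common point $(p',y')$ of their balls.
By (ii), in both constructions we may remove from $S$ the tiles of weight $0$ or $1$ at $p'$, adding the latter to $J(0)$.
After this, the two sets $S$ agree within distance $R'\sigma t(z)/2$ of $y'$, and so do the two sets $J(0)$.
Surround the point $q$ of each tile of either $S$ by a cube of radius $2R\sigma t(z)$.
Repeatedly replace two intersecting cubes by a cube containing both, whose side is the sum of their sides.
We end with disjoint cubes of side at most $8m'R\sigma t(z)$.
By locality, (iii) applies to both families, and the two families $F_{J(e)}$ agree on the cube containing $y'$, or at $y'$ if there is no such cube.
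Hence the two values coincide.
\end{proof}

\subsection{Coordinates}\label{sec:coord}

For $x,x'\in M_i$ and $\e\ge0$, put
\[|xx'|_\e:=|\beta(x)-\beta(x')|+\e|xx'|.\]
For $\e>0$ this is a metric, whose balls we denote by $B_\e(x,r)$.
They have size about $r$ in the horizontal directions and $r/\e$ in the others.
The metric is induced from $\R^A\times\e M_i$, so it is doubling with a constant independent of $\e$ and $i$.

\begin{dfn}\label{dfn:coord}
A map $\pi$ from a subset of $M_i$ to $\R^k$ or $\R^A$ is a \textit{$(\Lambda,\e)$-coordinate}, where $\Lambda\ge1$, if for all $x,x'$ in its domain,
\[\Lambda^{-1}|xx'|_0-\e|xx'|\le|\pi(x)-\pi(x')|\le\Lambda|xx'|_0+\e|xx'|.\]
\end{dfn}

This notion is unchanged when $M_i$, $\beta$, and $\pi$ are rescaled by a common factor.
The first part of the next lemma is the usual application of invariance of domain (cf.\ \cite{F:iso}).

\begin{lem}\label{lem:open}
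Let $U\subset M_i$ be open and let $\pi:U\to\R^k$ be a $(\Lambda,\e)$-coordinate, where $\e+\nu_i\le c/\Lambda$.
Then $\pi$ is a topological submersion.
Moreover, let $K\subset U$ be compact, $x\in K$, $y\in\R^k$, and $s:=|y-\pi(x)|$.
If the set
\[\{x'\in K\mid|xx'|\le C\Lambda s,\ |\pi(x')-\pi(x)|\le s\}\]
lies in the interior of $K$, then it contains a point mapped to $y$.
\end{lem}

\begin{proof}
Use normal coordinates on a very small ball around a point $x_0\in U$.
The sets $G_a$ are upper semicontinuous.
Hence, by \eqref{eq:conc} and Proposition \ref{prop:plane}, two points of this ball with difference $\Delta$ satisfy $|xx'|_0\ge c|\Delta^H|-C\nu_i|\Delta|$, where $H=H_{x_0}$.
Thus
\[|\pi(x)-\pi(x')|\ge c\Lambda^{-1}|\Delta^H|-C(\e+\nu_i)|\Delta|.\]
It follows that $\pi$ and the projection to $H^\perp$ together form a bi-Lipschitz map to $\R^n$.
It is a chart by invariance of domain.
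Similarly, $\pi$ restricted to $H$ is a $C\Lambda$-bi-Lipschitz open embedding.
So every $y'$ close enough to $\pi(x_0)$ has a preimage within $C\Lambda|y'-\pi(x_0)|$ of $x_0$.

Now take the largest $u\in[0,1]$ for which $(1-u)\pi(x)+uy$ has a preimage in $K$ within $C\Lambda us$ of $x$.
This preimage is an interior point of $K$, so the previous paragraph shows that $u=1$.
\end{proof}

Next we glue two coordinates.
Their fibers are different, so there is no transition map between them.
However, there is an approximate transition map on every scale, and Lemma \ref{lem:fam} assembles these.

\begin{lem}\label{lem:two}
For any $\Lambda_0\ge1$ and $\eta>0$ there is $\delta>0$ such that for any $\Lambda$ there is $\Lambda'$ such that for any $\e'>0$ the following holds if $\e$ and $\nu_i$ are small enough.
Let $S_0,S_1\subset M_i$ and $r>0$.
For $j=0,1$, let $U_j$ be the $r$-neighborhood of $S_j$ for $|\cdot|_\e$ and let $\pi_j:U_j\to\R^k$ be a $(\Lambda,\e)$-coordinate.
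Suppose $|\pi_0-\pi_1|\le\delta r$ on $U_0\cap U_1$ and
\begin{equation}\label{eq:coarse}
|xx'|_0\le\Lambda_0|\pi_0(x)-\pi_0(x')|+\delta r\qquad\text{on }U_0.
\end{equation}
Then there is a $(\Lambda',\e')$-coordinate $\pi:S_0\to\R^k$ such that $\pi=\pi_1$ on $S_0\cap S_1$ and $|\pi-\pi_0|\le\eta r$.
\end{lem}

\begin{proof}
We may assume that $r=1$ and $S:=S_0\cap S_1\neq\emptyset$.
Put $c_0:=1/(20\Lambda_0)$ and $\eta_1:=\min\{\eta,c_0c_1\}/100$.
Let $\delta_1\le\eta_1$ be given by Lemma \ref{lem:fam} for $\eta_1$, and put $\delta:=\delta_1c_0/10$.
We will choose $\lambda>0$ small in terms of $\Lambda$ and $\e'$, and then $\e\ll\lambda$.
Let $P:=\lambda M_i$.
The embedding $x\mapsto(x,\pi_0(x))$ of $U_0$ into $P\times\R^k$ induces the metric
\[\rho(x,x'):=\max\{\lambda|xx'|,|\pi_0(x)-\pi_0(x')|\}.\]
By \eqref{eq:coarse}, $\rho(x,x')\le3c_0$ implies $|xx'|_\e<1/2$.
Suppose $C\Lambda\lambda\le1$.
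If $x\in S_0$ and $|y-\pi_0(x)|\le c_0$, then Lemma \ref{lem:open} provides a point $\tilde x$ with $\pi_0(\tilde x)=y$ and $\rho(x,\tilde x)=|y-\pi_0(x)|$.
We call it a lift of $y$ from $x$.
On $U_0\cap U_1$ we have
\begin{equation}\label{eq:trans}
\Lambda^{-2}|\Delta\pi_0|-2\Lambda^2\frac\e\lambda\rho\le|\Delta\pi_1|\le\Lambda^2|\Delta\pi_0|+2\Lambda^2\frac\e\lambda\rho,
\end{equation}
where $\Delta$ denotes the difference of the values at two points at $\rho$-distance $\rho$.

For $x\in S_0$ put $t(x):=\min\{c_0,\rho(x,S)\}$.
Call $x$ \textit{near} if $\rho(x,S)\le c_0$ and \textit{far} otherwise.
For far $x$, put $h_x:=\id$.
Let $x$ be near with $t(x)>0$.
Its $\rho$-ball of radius $t(x)$ lies in $U_1$.
By \eqref{eq:trans}, sending a point of $B(\pi_0(x),t(x))$ to the $\pi_1$-image of a lift is $\Lambda^2$-bi-Lipschitz up to an additive error $4\Lambda^2(\e/\lambda)t(x)$.
If $\e/\lambda$ is small, the Arzel\`a-Ascoli argument gives a $\Lambda^2$-bi-Lipschitz map $h_x$ on this ball such that
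\begin{equation}\label{eq:approx}
|\pi_1-h_x\circ\pi_0|\le\frac{\delta_1t(x)}{10\Lambda^2}\qquad\text{on }\{\rho(x,\cdot)<t(x)\}.
\end{equation}
In particular $|h_x-\id|\le\delta_1c_0/5$.

These maps satisfy the assumption of Lemma \ref{lem:fam}.
Indeed, let $\rho(x,x')\le t(x)/10$.
If both points are near, we apply \eqref{eq:approx} for $x$ and $x'$ to lifts from $x$.
If one is far, then $t(x)\ge0.9c_0$ and both maps are $\delta_1c_0/5$-close to the identity.
In each case $h_x^{-1}\circ h_{x'}$ is defined on the required ball by degree theory, and it is $\delta_1t(x)$-close to the identity.
With $\Psi$ from Lemma \ref{lem:fam}, define
\[\pi(x):=\begin{cases}\Psi(x,\pi_0(x))&\text{if }t(x)>0,\\\pi_1(x)&\text{if }t(x)=0.\end{cases}\]
If $t(x)>0$, then $\pi(x)=h_x(y)$ for some $y$ with $|y-\pi_0(x)|\le\eta_1t(x)$.
Hence $|\pi-\pi_0|\le2\eta_1$ on $S_0$.

We claim that for some $L$ independent of $\lambda$ and $\e$,
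\begin{equation}\label{eq:goal}
L^{-1}|\Delta\pi_0|-L\lambda|xx'|\le|\Delta\pi|\le L(|\Delta\pi_0|+\lambda|xx'|)
\end{equation}
for all $x,x'\in S_0$.
Assume $t(x)\ge t(x')$ and put $\rho:=\rho(x,x')$.
If $\rho<c_1t(x)$, this is Lemma \ref{lem:fam}(1).
Suppose $\rho\ge c_1t(x)$.
If $t(x)=c_0$, then $|\Delta\pi-\Delta\pi_0|\le4\eta_1\le\rho/2$, which suffices.
Otherwise both points are near.
Let $\tilde x$ be a lift from $x$ of the point $y$ above, or $\tilde x:=x$ if $t(x)=0$.
Then $\rho(x,\tilde x)\le\rho/100$, and $|\pi(x)-\pi_1(\tilde x)|\le\rho/(100\Lambda^2)$ by \eqref{eq:approx}.
The same holds for $x'$.
Applying \eqref{eq:trans} to $\tilde x$ and $\tilde x'$, we get
\[\Lambda^{-2}(|\Delta\pi_0|-\rho/2)\le|\Delta\pi|\le2\Lambda^2\rho,\]
which again suffices.
By \eqref{eq:goal}, $\pi$ is an $(L\Lambda,2L\lambda)$-coordinate.
It remains to require $2L\lambda\le\e'$.
\end{proof}

The next proposition glues infinitely many coordinates defined on different scales.
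Note that $\gamma$ does not depend on $\Lambda$, and $\Lambda'$ does not depend on $\e'$.

\begin{prop}\label{prop:glue}
For any $\Lambda_0\ge1$ there is $\gamma>0$ such that for any $\Lambda$ there is $\Lambda'$ such that for any $\e'>0$ the following holds if $\e$ and $\nu_i$ are small enough.
Let $W\subset\R^A$ be closed and $\Omega\subset\Omega^+\subset M_i$.
Let $\tau:\Omega^+\to[0,\infty)$ be $1$-Lipschitz for $|\cdot|_\e$, with $B_\e(x,\tau(x))\subset\Omega^+$ for all $x\in\Omega$.
Let $\Pi:\Omega^+\to\R^A$ satisfy
\begin{equation}\label{eq:ref}
|\Pi(x)-\Pi(x')-(\beta(x)-\beta(x'))|\le\gamma(\tau(x)+|xx'|_\e).
\end{equation}
Suppose that $\Pi(x)\in W$ whenever $\tau(x)=0$, and that for each $x\in\Omega$ with $\tau(x)>0$,
\begin{enumerate}
\item $W\cap B(\Pi(x),10\tau(x))$ is $\Lambda_0$-bi-Lipschitz to an open subset of $\R^k$;
\item there is a $(\Lambda,\e)$-coordinate $\pi_x:B_\e(x,\tau(x))\to W$ with $|\pi_x-\Pi|\le\gamma\tau(x)$.
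\end{enumerate}
Then there is a $(\Lambda',\e')$-coordinate $\pi:\Omega\to W$ with $|\pi-\Pi|\le\tau$.
\end{prop}

\begin{proof}
Take a maximal family of points $x_\alpha\in\Omega$ with $\tau_\alpha:=\tau(x_\alpha)>0$ such that the balls $B_\e(x_\alpha,\tau_\alpha/1000)$ are disjoint.
The concentric balls of radius $\tau_\alpha/100$ cover $\Omega\cap\{\tau>0\}$.
By the doubling property, we can color the indices by $1,\dots,m$, with $m\le C$, so that the balls of radius $\tau_\alpha/4$ of each color are disjoint.
For $0\le l\le2m$, put $B_\alpha^l:=B_\e(x_\alpha,(2-l/2m)\tau_\alpha/100)$.
Let $O_\nu^l$ be the union of the $B_\alpha^l$ of color at most $\nu$.

Call a pair $x,x'$ \textit{distant} if $|xx'|_\e\ge\min\{\tau(x),\tau(x')\}/(1000m)$.
Choose $\gamma_m\ll1/m$.
If $\gamma\le\gamma_m$ and $|\pi-\Pi|\le\gamma_m\tau$ at a distant pair, then \eqref{eq:ref} gives
\[\bigl||\pi(x)-\pi(x')|-|xx'|_0\bigr|\le|xx'|_\e/2.\]
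So distant pairs automatically satisfy the inequalities of a $(2,\e)$-coordinate.

By induction on $\nu$ we construct a $(\Lambda_\nu',\e_\nu)$-coordinate $\pi:O_\nu^{2\nu}\to W$ with $|\pi-\Pi|\le\gamma_\nu\tau$.
For $\nu=1$ take the maps $\pi_{x_\alpha}$.
Let $\alpha$ have color $\nu+1$.
In the chart (1) at $x_\alpha$, apply Lemma \ref{lem:two} to
\[S_0=B_\alpha^{2\nu+1},\quad S_1=S_0\cap O_\nu^{2\nu+1},\quad r=\frac{\tau_\alpha}{1000m},\quad\pi_0=\pi_{x_\alpha},\quad\pi_1=\pi,\]
with $\Lambda_0\e_\nu\ge\e$ in place of $\e$.
The $r$-neighborhood of $S_1$ lies in $O_\nu^{2\nu}$.
The other assumptions follow from \eqref{eq:ref} if $\gamma\le\gamma_\nu$ are small enough.
The resulting map is close to $\pi_0$, so it takes values in the image of the chart.
This extends $\pi|_{O_\nu^{2\nu+1}}$ to $O_{\nu+1}^{2\nu+1}$.
Any two points of $O_{\nu+1}^{2\nu+2}$ either are distant or lie in a common $B_\alpha^{2\nu+1}$, so the extension is a coordinate on $O_{\nu+1}^{2\nu+2}$.

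By the order of the quantifiers in Lemma \ref{lem:two}, we can first choose $\gamma_{m-1},\dots,\gamma_1,\gamma$, then $\Lambda_1',\dots,\Lambda_m'$, and finally $\e_m=\e',\e_{m-1},\dots,\e_1,\e$.
At the end put $\pi:=\Pi$ where $\tau=0$.
Every pair containing such a point is distant.
\end{proof}

\section{Proof of the main theorem}\label{sec:prf}

In this section $k\neq4$.
We first define tame models, near which coordinates exist.
We then show that all models are tame, by considering a maximal model that is not.

\begin{dfn}\label{dfn:tame}
A model $N$ is \textit{tame} if there are $\Lambda,r>0$ and a neighborhood $\mathcal U$ of $N$ in $\mathcal N$ with the following property.
For any $\e>0$ and all large $i$, if $N(x,t)\in\mathcal U$, then there is a $(\Lambda,\e)$-coordinate $B_\e(x,rt)\to\R^k$.
A point $w\in N$ is \textit{tame} if $N-w$ is tame.
\end{dfn}

The tame models form an open set.
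By Lemma \ref{lem:move}, if $\sigma^{-1}N$ is tame for some $\sigma\in(0,1]$, then so is $N$.

\begin{lem}\label{lem:real}
Let $K$ be a compact set of tame points of a model $N$.
Then $N$ is a Lipschitz manifold near $K$.
Moreover, there are $\Lambda,r>0$ such that for any $\eta>0$ there is a neighborhood $\mathcal U$ of $N$ with the following property.
For any $\e>0$ and all large $i$, if $N(x,t)\in\mathcal U$, then there is a map
\[\pi:\Omega:=\{x'\mid|xx'|\le t/\e,\ \dist(b_{x,t}(x'),K)\le r\}\to N\]
such that $t\pi$ is a $(\Lambda,\e)$-coordinate and $|\pi-b_{x,t}|\le\eta$.
\end{lem}

\begin{proof}
By compactness, there are $\Lambda_1,r>0$ and an open set $\mathcal U_1\subset\mathcal N$ with two properties.
It contains $N-w$ for all $w\in N$ within $2r$ of $K$, and Definition \ref{dfn:tame} holds for it with the constants $\Lambda_1$ and $3r$.

We claim that for any $\eta_1>0$ there is a neighborhood $\mathcal U$ of $N$ such that the following holds for any $\e,\e_1>0$ and large $i$.
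If $N(x,t)\in\mathcal U$ and $x'\in\Omega$, then there is $\pi':B_{\e_1}(x',rt)\to N$ such that $t\pi'$ is a $(\Lambda_1^2,\e_1)$-coordinate and $|\pi'-b_{x,t}|\le\eta_1$.

Suppose not.
For each member $\mathcal U_j$ of a neighborhood basis of $N$, there are $\e_j,\e_{1j}$ and counterexamples $x_j,t_j,x'_j$ with $i_j$ as large as we please.
Put $b_j:=b_{x_j,t_j}$ and $B_j:=B_{\e_{1j}}(x'_j,3rt_j)$.
By Lemma \ref{lem:move}, taking each $i_j$ large enough, we may assume the following.
\begin{itemize}
\item $b_j(x'_j)\to w\in N$ with $\dist(w,K)\le r$, and $N(x'_j,t_j)\to N-w$.
\item The sets $b_j(B_j)$ converge to a subset of $N$ containing $N\cap B(w,3r)$.
\item There is a $(\Lambda_1,\e_{1j}/j)$-coordinate $\pi_j:B_j\to\R^k$ with $\pi_j(x'_j)=0$.
\end{itemize}
Since $(\e_{1j}/j)\diam B_j=o(t_j)$, the images of the maps $(b_j,\pi_j/t_j)$ subconverge to the graph of a $\Lambda_1$-bi-Lipschitz map $\psi$.
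As $N$ is a topological $k$-manifold, $\psi$ is an open embedding on $N\cap B(w,3r)$.
For large $j$, the map $\psi^{-1}\circ(\pi_j/t_j)$ is defined on $B_{\e_{1j}}(x'_j,rt_j)$ and has the required properties.
This contradiction proves the claim.
The same limit argument gives a $\Lambda_1$-bi-Lipschitz chart on $N\cap B(w,3r)$ for every $w\in N$ within $2r$ of $K$.

Now apply Proposition \ref{prop:glue} with $\Lambda_0=\Lambda_1$, $W=tN$, $\Pi=tb_{x,t}$, and the constant function $\tau=t\min\{\eta,r/10\}$.
Its assumptions hold if $\eta_1$ and $\mathcal U$ are small and $i$ is large.
The resulting constant depends only on $\Lambda_1$.
\end{proof}

The next lemma uses closed hyperbolic manifolds in the manner of \cite{Su}.

\begin{lem}\label{lem:cone}
Let $N$ be a model isometric to $\R^l\times C(\Sigma)$, where the Euclidean cone $C(\Sigma)$ contains no lines.
If all points outside the axis $\R^l\times\{o\}$ are tame, then $N$ is bi-Lipschitz homeomorphic to $\R^k$.
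\end{lem}

\begin{proof}
We may assume $l<k$.
Since $N$ has no essential singular points, $\rad\Sigma>\pi/2$.
So $\Sigma$ is homeomorphic to $S^m$, where $m=k-l-1$, and $m\ge1$ because $C(\Sigma)$ is not a line.
Write the points outside the axis as $(u,r,\xi)\in\R^l\times(0,\infty)\times\Sigma$, and regard $(u,r)$ as a point of the upper half-space $\mathbb H^{l+1}$.
The length element of $N$ is $r$ times that of $\mathbb H^{l+1}\times\Sigma$.

Take a closed manifold $Z$ covered by $\mathbb H^{l+1}$ (\cite{Bo}; a circle if $l=0$).
By Lemma \ref{lem:real}, $Z\times\Sigma$ is a closed Lipschitz $k$-manifold.
By Theorem \ref{thm:app}, the product homeomorphism $Z\times\Sigma\to Z\times S^m$ is close to a bi-Lipschitz one.
This lifts to a bi-Lipschitz homeomorphism $\mathbb H^{l+1}\times\Sigma\to\mathbb H^{l+1}\times S^m$ that moves the first component by a bounded distance.
It changes $r$ by a bounded factor, so it is bi-Lipschitz for the length metrics of the complements of the axes in $N$ and $\R^k$.
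The axes have codimension at least two, so the completions of these length spaces are $N$ and $\R^k$.
\end{proof}

In the following proof we stop at the first scale on which the model leaves a neighborhood of a fixed cone.
This is analogous to the neck regions of Jiang-Naber \cite{JN}, with the order $\preceq$ in place of the volume ratio.

\begin{thm}\label{thm:tame}
Every model is tame.
\end{thm}

\begin{proof}
\textit{Step 1.
A maximal counterexample.}
Suppose some model is not tame.
Such models form a closed set invariant under magnification, so some of them lie in $\mathcal N_0$.
Let $W$ be a maximal one among these.
Then every model $N\succeq W$ other than $W$ is tame.

For $\sigma\le1$, the model $\sigma^{-1}W\succeq W$ is not tame, so it equals $W$.
Thus $W$ is a cone in $\R^A$, and its Alexandrov metric is a Euclidean cone with vertex $0$.
For $w\in W$ we have $W-w\succeq\lim_{\sigma\to0}\sigma(W-w)=W$.
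Equality makes $w$ another vertex, and then $w$ lies in the maximal Euclidean factor.
Hence Lemma \ref{lem:cone} applies, and $W$ is $\Lambda_0$-bi-Lipschitz to $\R^k$ for some $\Lambda_0$.

The set $E:=\{w\in\R^A\mid W+w=W\text{ as sets}\}$ is a closed subgroup invariant under dilations.
So it is a linear subspace contained in $W$.
Let $\pr$ be a linear projection of $\R^A$ with kernel $E$.

\textit{Step 2.
Choice of neighborhoods.}
Let $\gamma$ be given by Proposition \ref{prop:glue} for $\Lambda_0$, and put $\gamma':=\min\{\gamma,1\}/100$.
By compactness and Theorem \ref{thm:stab}, $W$ has a closed neighborhood $\mathcal V$ in $\mathcal N$ such that
\begin{itemize}
\item[(a)] if $N\in\mathcal V$, $N-w\in\mathcal V$, and $|w|\le1$, then $|\pr w|<\gamma'$;
\item[(b)] every $N\in\mathcal V$ admits an open embedding $\varphi:N\cap B(0,2)\to W$ with $|\varphi-\id|\le\gamma'$.
\end{itemize}
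Let $\mathcal G$ be the set of $N\in\mathcal N_0$ such that $W\preceq N_1\preceq N$ for some $N_1$ outside the interior of $\mathcal V$.
It is compact and consists of tame models.
Let $\mathcal G'$ be a compact neighborhood of $\mathcal G$ in $\mathcal N$ consisting of tame models.

There is a neighborhood $\mathcal U$ of $W$ such that for any $\e>0$ and large $i$, if $N(x_0,t)\in\mathcal U$, then
\begin{itemize}
\item[(c)] $N(x_0,s)\in\mathcal V$ for $t/100\le s\le t$;
\item[(d)] if $x\in B_\e(x_0,t)$, $s\le s'\le t$, and $N(x,s')\notin\mathcal V$, then $N(x,s)\in\mathcal G'$.
\end{itemize}
Indeed, (c) follows from Lemma \ref{lem:move} because $W$ is a cone.
If (d) fails for every $\mathcal U$, the same lemma yields $x_j$ and $s_j\le s'_j\le t_j\to0$ such that
\[N(x_j,t_j)\to W-w,\qquad N(x_j,s'_j)\notin\mathcal V,\qquad N(x_j,s_j)\notin\mathcal G'\]
for some $w\in W$.
If $R_j\to\infty$ slowly enough, then $N(x_j,R_jt_j)\to W$.
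By Lemma \ref{lem:order}(2), the limit of $N(x_j,s_j)$ lies in $\mathcal G$, a contradiction.

We will show that Definition \ref{dfn:tame} holds for $W$ with this $\mathcal U$ and $r=1/100$.
Let $\e$ be small, let $i$ be large depending on $\e$, and let $N(x_0,t)\in\mathcal U$.
Put $\Omega:=B_\e(x_0,t/100)$ and $\Omega^+:=B_\e(x_0,t/50)$.

\textit{Step 3.
The scale function and the reference map.}
Call a pair $(z,s)$ with $z\in B_\e(x_0,t)$ and $0<s\le t$ \textit{conical} if $N(z,s')\in\mathcal V$ for all $s'\in[s,t]$.
Put
\[\rho(x):=\inf\{s+|xz|_\e\mid(z,s)\text{ is conical}\},\qquad\tau:=\rho/5.\]
The function $\rho$ is $1$-Lipschitz for $|\cdot|_\e$, and $\rho\le3t/100$ on $\Omega^+$ by (c).
If $\rho(x)>0$, choose a conical pair $(z_x,s_x)$ with $s_x+|xz_x|_\e\le2\rho(x)$.
If $\rho(x)=0$, put $z_x:=x$.
Define
\[\Pi(x):=\beta(x)-\pr\beta(z_x).\]
Where $\rho=0$, we have $\Pi\in E\subset W$.

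Let $x,x'\in\Omega^+$ have positive $\rho$, and put $s:=s_x+s_{x'}+|z_xz_{x'}|_\e$.
Then $s\le4\rho(x)+3|xx'|_\e\le t$, so both $N(z_x,s)$ and $N(z_{x'},s)$ lie in $\mathcal V$.
By (a) and Lemma \ref{lem:move},
\begin{equation}\label{eq:axis}
|\pr(\beta(z_x)-\beta(z_{x'}))|\le\gamma's\le\gamma'(20\tau(x)+3|xx'|_\e).
\end{equation}
If $\rho$ vanishes at $x$ or $x'$, the last bound follows by approximating that point by conical pairs with $s\to0$.
Hence \eqref{eq:ref} holds.

\textit{Step 4.
Local coordinates.}
Let $\mathcal E$ be the set of pairs $(N,w)$ with $N\in\mathcal V$, $w\in N$, and $|w|\le1$ such that $4(N-w')\in\mathcal G'$ for all $w'\in N\cap B(w,1/5)$.
It is compact and does not depend on $\e$.

For $(N,w)\in\mathcal E$, the set $N\cap B(w,1/5)$ consists of tame points, so it is a Lipschitz manifold.
By (b) and Theorem \ref{thm:app}, it has a locally bi-Lipschitz embedding into $W$ that is $2\gamma'$-close to the identity.
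This embedding is bi-Lipschitz on compact subsets.
Compose it with the map of Lemma \ref{lem:real} for $K=N\cap\bar B(w,1/8)$ and $\eta=\gamma'$.
By the compactness of $\mathcal E$, we obtain a constant $\Lambda$ and a neighborhood $\mathcal E'$ of $\mathcal E$ in $\mathcal N\times\R^A$, both independent of $\e$, with the following property for large $i$.
\begin{itemize}
\item[(e)] If $|xz|\le s/\e$ and $(N(z,s),b_{z,s}(x))\in\mathcal E'$, then there is $\pi:B_\e(x,s/10)\to W$ such that $s\pi$ is a $(\Lambda,\e)$-coordinate and $|\pi-b_{z,s}|\le3\gamma'$.
\end{itemize}

Let $x\in\Omega$ with $\rho(x)>0$, and put $z:=z_x$ and $s:=2\rho(x)$.
We claim that (e) applies if $i$ is large, uniformly in $x$.
It suffices to show that any limit $(N,w)$ of such pairs $(N(z,s),b_{z,s}(x))$ as $i\to\infty$ lies in $\mathcal E$.
Clearly $N\in\mathcal V$, $w\in N$, and $|w|\le1$.
Any $w'\in N\cap B(w,1/5)$ is a limit of values $b_{z,s}(x')$ with $|xx'|\le C\rho(x)$.
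As $\e$ is small, $|xx'|_\e<\rho(x)/2$, and hence $\rho(x')>\rho(x)/2$.
So the pair $(x',\rho(x)/2)$ is not conical.
By (d), $N(x',\rho(x)/2)\in\mathcal G'$.
These models converge to $4(N-w')$, which proves the claim.

With $\pi$ from (e), define on $B_\e(x,\tau(x))=B_\e(x,s/10)$
\[\pi_x:=s\pi+\beta(z)-\pr\beta(z).\]
This is a $(\Lambda,\e)$-coordinate.
It takes values in $W$, since $W$ is a cone invariant under $E$.
It is $30\gamma'\tau(x)$-close to $\beta-\pr\beta(z)$, which is $23\gamma'\tau(x)$-close to $\Pi$ by \eqref{eq:axis}.
Thus $|\pi_x-\Pi|\le\gamma\tau(x)$.

All assumptions of Proposition \ref{prop:glue} are now verified.
For any $\e'>0$, taking $\e\le\e'$ small and $i$ large, we obtain a $(\Lambda',\e')$-coordinate from $\Omega\supset B_{\e'}(x_0,t/100)$ to $W$, with $\Lambda'$ independent of $\e'$.
Composing with the bi-Lipschitz homeomorphism $W\to\R^k$ shows that $W$ is tame.
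This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to find, for our sequence $M_i$, a constant $\Lambda$ such that for each $\e>0$ the conclusion holds for large $i$.
Indeed, if the theorem failed, then for each integer $\Lambda$ there would be a sequence of counterexamples with a fixed $\e$, and these sequences could be merged into one converging to $X$.

Fix $p\in X$.
The models $N(\hat p,1)$ converge to $N=\beta(X)-\beta(p)$, which we identify with $X$ by Corollary \ref{cor:emb}.
By Theorem \ref{thm:tame}, Lemma \ref{lem:real} applies to $K=N$.
For small $\e$ and large $i$, its domain $\Omega$ is all of $M_i$.
Thus, for arbitrarily small $\eta$ and $\e$, we obtain for large $i$ a $(\Lambda,\e)$-coordinate $f:M_i\to X$ that is $C\eta$-close to $\theta_i$, with $\Lambda$ independent of $\eta$ and $\e$.
It is $C\Lambda$-Lipschitz.

Cover $X$ by finitely many bi-Lipschitz charts.
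By Lemma \ref{lem:open}, $f$ is a topological submersion and is $C\Lambda$-co-Lipschitz on small balls around each point.
Lifting shortest paths of $X$ as in that lemma shows that $f$ is $C\Lambda$-co-Lipschitz.
By Theorem \ref{thm:si}, $f$ is a locally trivial fibration, and its fiber is a closed manifold.
\end{proof}

\section{Generalization to arbitrary limit spaces}\label{sec:gen}

We now allow $X$ to have essential singular points and explain how the previous sections localize.

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Choose compact sets $\bar U\subset K_1\subset K_2\subset K_3$, each in the interior of the next, such that $K_3$ contains no essential singular points.
Lemma \ref{lem:link} uses the radius condition only at the point $p$.
Hence Proposition \ref{prop:plane} holds at all points over $K_3$, and Lemma \ref{lem:geod} holds for geodesics staying over $K_3$.
A blow-up based over $K_2$ only involves such geodesics, so Theorem \ref{thm:subm} holds for it.
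The proof of Corollary \ref{cor:emb} gives
\[|\beta(p)-\beta(q)|\ge c|pq|\qquad\text{for }p\in K_2,\ q\in X.\]
Consequently, if $x$ lies over $K_2$, then $B_\e(x,r)$ lies over the ball of radius $Cr+o(1)$ around $\theta_i(x)$, whatever $\e$ is.
So the results of Section \ref{sec:glue} apply to small balls $B_\e(x,r)$ centered over $K_2$.

We consider limits of configurations whose base points converge to an interior point $p$ of $K_2$, and we record $p$ as part of the model.
If the limit scale $t$ is positive, the model is $t^{-1}(\beta(K_2)-\beta(p))$, and we only use its points coming from the interior of $K_2$.
The models with $p$ in a given compact subset of this interior form a compact space.
Lemmas \ref{lem:move} and \ref{lem:real} hold for the points just mentioned.
The order $\preceq$ compares models of scale zero with the same $p$, and Lemma \ref{lem:order} is unchanged.

Suppose a model with base point $p$ is not tame.
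Then there is a maximal model $W$ of scale zero with base point $p$ that is not tame.
In the proof of Theorem \ref{thm:tame}, choose $\mathcal V$, $\mathcal G'$, and $\mathcal U$ to consist of models with small scale and base point close to $p$.
Then the whole construction takes place over a small neighborhood of $p$ and gives the same contradiction.

Thus Lemma \ref{lem:real} applies with $t=1$ and the compact set corresponding to $K_1$.
For large $i$, it gives a coordinate $f$ with values in $X$, defined on a neighborhood of the closure of $\theta_i^{-1}(K_1)$ and as close to $\theta_i$ as we wish.
Put $\hat U:=f^{-1}(U)$.
Since $f$ is close to $\theta_i$, the closure of $\hat U$ lies in the interior of the domain of $f$, and $\hat U$ contains the points required in the statement.
Hence $f:\hat U\to U$ is a proper topological submersion, and Theorem \ref{thm:si} completes the proof.
\end{proof}

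\end{document}
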